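\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\nul}{\mathrm{nul}}
\newcommand{\injrad}{\mathrm{injrad}}
\newcommand{\diff}{\mathrm{d}}

\begin{document}

\title[The growth of isometry-invariant geodesics]{The growth of isometry-invariant geodesics\\ and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a closed Riemannian manifold of dimension at least two whose fundamental group is infinite, and either virtually solvable or linear. We prove that an isometry homotopic to the identity has at least $c\,\ell^2/\log\ell$ invariant geodesics of length at most $\ell$ for all large $\ell$, and at least $c\,\ell^2$ along a diverging sequence of lengths. For closed geodesics and abelian fundamental groups, this improves the bound of Bangert and Hingston by a factor of $\ell$. We also prove that there are infinitely many invariant geodesics whenever the fundamental group is infinite and residually finite.
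\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main results}
Let $I$ be an isometry of a closed connected Riemannian manifold $(M,g)$ of dimension $n\geq2$. A unit speed geodesic $\beta:\R\to M$ is \textbf{$I$-invariant} if there is $L>0$ such that $I(\beta(t))=\beta(t+L)$ for all $t$. We call any such $L$ a \textbf{shift} of $\beta$, and we call the smallest shift $\tau(\beta)$ the \textbf{length} of $\beta$. We denote by $N_I(\ell)\in[0,\infty]$ the number of distinct images of $I$-invariant geodesics of length at most $\ell$. Thus $N_{\id}$ is the usual counting function of geometrically distinct closed geodesics. The variational theory of invariant geodesics goes back to Grove \cite{Grove73,Grove74}.

When $\pi_1(M)$ is infinite abelian, Bangert and Hingston \cite{BH} obtained the bound $N_{\id}(\ell)\geq c\,\ell/\log\ell$ for large $\ell$. Taimanov \cite{Tai} extended the existence of infinitely many closed geodesics to further groups, including the infinite solvable ones. Recently, Fernandes and Pering \cite{FP} proved the bound $c\,\ell/\log\ell$, even for Reeb flows, on manifolds having a suitable non-nilpotent class in loop homology. To our knowledge, no better bound is available for arbitrary metrics on manifolds with fundamental group $\Z$. On the two-sphere, in contrast, Albach \cite{Alb} has established quadratic growth.

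Less is known for an isometry $I$ that is only homotopic to the identity. Mazzucchelli \cite{Maz} found infinitely many $I$-invariant geodesics when $\pi_1(M)\cong\Z\oplus H$ with $H$ abelian and non-trivial. The case $\pi_1(M)\cong\Z$, conjectured there, was settled by Macarini and Mazzucchelli \cite{MM}. Neither theorem comes with a growth rate. Our main result provides one, for a much larger class of groups. A group is called linear if it embeds in $\mathrm{GL}_d(K)$ for some $d$ and some field $K$.

\begin{thm}\label{t:main}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension at least two. Assume that $\pi_1(M)$ is infinite, and either virtually solvable or linear. For every isometry $I$ homotopic to the identity,
\begin{equation}\label{e:main}
\liminf_{\ell\to\infty}\frac{N_I(\ell)\log\ell}{\ell^2}>0,
\qquad
\limsup_{\ell\to\infty}\frac{N_I(\ell)}{\ell^2}>0.
\end{equation}
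If $\pi_1(M)$ is not virtually cyclic, then $\liminf_{\ell\to\infty}N_I(\ell)/\ell^2>0$.
\end{thm}

The heart of the theorem is the case $\pi_1(M)\cong\Z$, where it improves on \cite{BH} already for $I=\id$. If one only asks for infinitely many invariant geodesics, the assumption on the group can be weakened further.

\begin{thm}\label{t:rf}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension at least two. Assume that $\pi_1(M)$ is infinite and residually finite, or that it has a residually finite quotient that is not virtually cyclic. Then every isometry homotopic to the identity has infinitely many invariant geodesics.
\end{thm}

Theorem~\ref{t:rf} rests on a group-theoretic result of Barnea, Camina, Ershov and Lewis \cite{BCEL}. For $I=\id$ it follows directly from that result and \cite{BH}; our contribution is the passage to general isometries.

\subsection{The method, and what remains open}
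The arguments of \cite{BH,Maz,MM} select one minimax geodesic in each of infinitely many components of the space of invariant paths, and then have to rule out high iterates. We count in two directions instead. For $\pi_1(M)\cong\Z$ and $m$ in an arithmetic progression, we show that the $m$-th component carries homology in linearly many degrees below the length $Cm$. A critical point accounts for boundedly many degrees, a principle that goes back to Gromoll and Meyer \cite{GM}, and a geodesic appears at most once in the component. The component therefore contains linearly many distinct geodesics. A version of the prime number argument of \cite{BH} then separates the components from one another. No iteration theory of the Morse index is needed.

The main work is to produce the homology classes. Rational coefficients do not suffice in general: for the mapping torus of a diffeomorphism of $S^3\times S^3$ acting hyperbolically on $H_3$, every non-contractible component of the loop space is rationally a circle. We work modulo a prime, and transport homology from the contractible component by an operation that increases lengths by a bounded amount. This operation is a chain-level form of the Chas--Sullivan product \cite{CS}, analysed through a spectral sequence like that of Cohen, Jones and Yan \cite{CJY}. Grodal and Lahtinen \cite{GL} compare twisted and untwisted loop spaces of classifying spaces by a similar module structure, and powers of a loop homology class are also the starting point of \cite{FP}.

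The exponent $2$ is the natural one for a Morse-theoretic count: on a flat two-torus, or on the product of a circle and a round sphere, the closed geodesics of length at most $\ell$ form $O(\ell^2)$ connected families. One would like to have $\liminf N_I(\ell)/\ell^2>0$ for every infinite fundamental group. We fall short of this in two respects. For virtually cyclic groups we cannot remove the logarithm from the first inequality in~\eqref{e:main}. For groups outside the scope of Theorem~\ref{t:rf} we do not obtain infinitely many invariant geodesics in general. The latter problem appears to be open even for $I=\id$ and $b_1(M)=1$, where Contreras and Mazzucchelli \cite{CM} have solved it for generic metrics.

\subsection{Organization of the paper}
Section~\ref{s:prelim} sets up the variational problem and proves an arithmetic constraint on the shifts of invariant geodesics. Section~\ref{s:homology} is purely topological, and constructs the homology classes for $\pi_1(M)\cong\Z$. Section~\ref{s:mult} contains the proofs of Theorems~\ref{t:main} and~\ref{t:rf}.

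\section{Preliminaries}\label{s:prelim}

From now on $I$ is homotopic to the identity, and $I_t$ is a smooth homotopy with $I_0=\id$ and $I_1=I$. The letters $c$ and $C$ stand for positive constants that may change from line to line.

\subsection{The energy function}
Let $\GG$ be the set of unit speed $I$-invariant geodesics up to time translation, and $\GG(\ell)$ the subset of those of length at most $\ell$. Two geodesics with the same image differ by a translation and possibly a reversal of time, so
\[
N_I(\ell)\leq\#\GG(\ell)\leq 2N_I(\ell).
\]
Both theorems are trivial if some $\GG(\ell)$ is infinite. We therefore make the \textbf{standing assumption} that $\GG(\ell)$ is finite for every $\ell$.

Let $\Lambda(M;I)$ be the Hilbert manifold of $W^{1,2}_{\mathrm{loc}}$ curves $\gamma:\R\to M$ with $\gamma(t+1)=I(\gamma(t))$. The energy $E(\gamma)=\int_0^1|\dot\gamma|^2\,\diff t$ satisfies the Palais--Smale condition \cite{Grove73}, and so has a minimum on each component. Its critical points are the constant curves at fixed points of $I$, and the curves $t\mapsto\beta(Lt+s)$, where $\beta\in\GG$ and $L$ is a shift of $\beta$. As $s$ varies, the latter curves form a \textbf{critical orbit}, which we denote by $(\beta,L)$. Its energy is $L^2$.

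By \cite[Theorem~2.4]{Grove74}, the closure of the critical orbit of a non-periodic invariant geodesic contains uncountably many critical orbits. Under the standing assumption, every $\beta\in\GG$ is thus periodic. We write $P(\beta)$ for its minimal period. Then $\tau(\beta)\leq P(\beta)$ and $P(\beta)\geq2\,\injrad(M,g)$, and the shifts of $\beta$ are the numbers $\tau(\beta)+jP(\beta)$ with $j\geq0$ an integer. In particular,
\begin{equation}\label{e:iterates}
\beta\text{ gives at most }1+\ell/P(\beta)\text{ critical orbits of energy at most }\ell^2.
\end{equation}

We shall need only the following standard piece of Morse theory.

\begin{lem}\label{l:morse}
Let $\widehat\Lambda$ be a covering space of a component $\Lambda'$ of $\Lambda(M;I)$, and let $\F$ be a field. Assume that a non-zero class in $H_k(\widehat\Lambda;\F)$ is represented by a cycle lying over $\{E<b\}$. Then $\Lambda'$ contains a critical point $\gamma$ with $E(\gamma)<2b$ and $\ind(\gamma)\leq k\leq\ind(\gamma)+2n$.
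\end{lem}

\begin{proof}
Choose a regular value $b'\in(b,2b)$. As in \cite[\S16]{Mil}, the set $\Lambda'\cap\{E\leq b'\}$ deformation retracts onto a compact manifold with boundary made of broken geodesics, on which $E$ has the same critical points, Morse indices and nullities. Perturb $E$ in the interior of this manifold to a $C^2$-close Morse function. Each critical point of the perturbation is close to a critical point $\gamma$ of $E$, and its index lies between $\ind(\gamma)$ and $\ind(\gamma)+\nul(\gamma)$. Moreover $\nul(\gamma)\leq2n$, because the kernel of the Hessian consists of Jacobi fields. Hence the sublevel set is homotopy equivalent to a CW complex whose cells have dimensions in the intervals $[\ind(\gamma),\ind(\gamma)+2n]$. The same is true of its preimage in $\widehat\Lambda$. This preimage has non-zero homology in degree $k$, so there is a $k$-cell.
\end{proof}

\subsection{Topology of the space of invariant paths}\label{s:topology}
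Following a loop $\gamma$ by the track $t\mapsto I_t(\gamma(0))$, each at double speed, defines a homotopy equivalence $\iota:\Lambda(M;\id)\to\Lambda(M;I)$; see \cite[Lemma~3.6]{Grove73}. It preserves the starting point of each curve, and
\begin{equation}\label{e:iota}
E(\iota(\gamma))\leq2E(\gamma)+C.
\end{equation}
The components of $\Lambda(M;I)$ thus correspond to the conjugacy classes of $\pi_1(M)$. On the component of an element of word length $R\geq1$, the minimum of $E$ is at most $CR^2$. Since the fixed point set of $I$ is a compact submanifold, only finitely many components contain constant curves.

Let $M'\to M$ be a Riemannian covering of finite degree $D$. The homotopy $I_t$ lifts to a homotopy from the identity to an isometry $I'$ of $M'$. An $I'$-invariant geodesic projects to an $I$-invariant one of no greater length, and each geodesic has at most $D$ lifts. Hence
\begin{equation}\label{e:cover}
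N_{I'}(\ell)\leq 2D\,N_I(\ell),
\end{equation}
and we are free to pass to finite covers when proving lower bounds.

Suppose now that we are given a surjective homomorphism $\pi_1(M)\to\Z^b$. We represent it by a harmonic $\R^b$-valued one-form $\omega$. As $I$ is an isometry acting trivially on cohomology, $I^*\omega=\omega$. It follows that $\rho(\gamma)=\int_0^1\gamma^*\omega$ is locally constant on $\Lambda(M;I)$, and that the integral $\theta\in\R^b$ of $\omega$ along the track $t\mapsto I_t(x)$ does not depend on $x$. On the component of an element with image $m\in\Z^b$ we have $\rho\equiv\theta+m$.

For $\beta\in\GG$ we set $d(\beta)=\int_0^{P(\beta)}\beta^*\omega\in\Z^b$. If the critical orbit $(\beta,L)$ lies in a component as above, then
\begin{equation}\label{e:degree}
\theta+m=\frac{L}{P(\beta)}\,d(\beta).
\end{equation}
Indeed, for positive integers $s$, the integral of $\beta^*\omega$ over $[0,sL]$ equals $s(\theta+m)$ by invariance, and equals $sL\,d(\beta)/P(\beta)+O(1)$ by periodicity.

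\subsection{Shifts and periods}
For closed geodesics, the ratio $L/P(\beta)$ in~\eqref{e:degree} is an integer. The next lemma is the substitute for this fact. Let $G$ be the closure of the group generated by $I$ in the isometry group of $(M,g)$. It is a compact abelian Lie group. We denote by $G_0$ its identity component, which is a possibly trivial torus, and we set $\kappa=[G:G_0]$.

Given $\beta\in\GG$, the isometries that act on $\beta$ by time translation form a closed group containing $I$. So there is a continuous homomorphism $\chi_\beta:G\to\R/P(\beta)\Z$ such that $\phi(\beta(t))=\beta(t+\chi_\beta(\phi))$ for all $\phi\in G$. We call $\beta$ \textbf{ordinary} if $\chi_\beta$ vanishes on $G_0$, and \textbf{exceptional} otherwise.

\begin{lem}\label{l:ordinary}
There are only finitely many exceptional geodesics. If $\beta$ is ordinary, then $\kappa L/P(\beta)$ is an integer for every shift $L$ of $\beta$.
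\end{lem}

\begin{proof}
The second assertion holds because $I^\kappa\in G_0$ and $\chi_\beta(I^\kappa)=\kappa L$ modulo $P(\beta)$.

If $\beta$ is exceptional, then $\chi_\beta$ induces an isomorphism $G_0/H\to\R/P(\beta)\Z$, where $H$ is the isotropy group of $\dot\beta(0)$ for the action of $G_0$ on the unit tangent bundle. A torus acting smoothly on a closed manifold has finitely many isotropy groups. For each such group $H$ of codimension one, choose a Killing field $Y_H$ in the Lie algebra of $G_0$ such that $\exp(sY_H)$, $s\in[0,1]$, goes once around the circle $G_0/H$ and closes up there. Then
\[
\tau(\beta)\leq P(\beta)=|Y_H(\beta(0))|\leq\max_{H}\|Y_H\|_\infty.
\]
The exceptional geodesics thus have bounded length, and the standing assumption applies.
\end{proof}

\section{Loop space homology for infinite cyclic fundamental groups}\label{s:homology}

In this section $M$ is orientable and $\pi_1(M)=\Z$. We denote by $\Mt$ the universal cover, and by $T$ the generating deck transformation.

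\subsection{The statement}
It is convenient to use Moore loops, that is, $W^{1,2}$ loops $\gamma:[0,a]\to M$ of arbitrary duration $a>0$. Linear reparametrization $\gamma\mapsto(a,\bar\gamma)$ identifies the space of these loops with $(0,\infty)\times\Lambda(M;\id)$. Concatenation of loops with the same base point is continuous and associative. The \textbf{size}
\begin{equation}\label{e:size}
S(\gamma)=a+\int_0^a|\dot\gamma|^2\,\diff t=a+\frac{E(\bar\gamma)}{a}\geq2\sqrt{E(\bar\gamma)}
\end{equation}
is continuous, and additive under concatenation.

Let $\LL_m$ be the component of the Moore loops of degree $m\in\Z$. The base point map $\LL_m\to M$ is a fibre bundle, whose fibre is homotopy equivalent to the connected space $\Omega\Mt$ of based loops in $\Mt$. We shall work with the infinite cyclic cover
\[
\PP_m=\Mt\times_M\LL_m
\]
of $\LL_m$. Its elements can be viewed as Moore paths in $\Mt$ going from some point $x$ to $T^mx$. In particular $\PP_0\simeq\Lambda(\Mt;\id)$. We say that a homology class of $\PP_m$ has size less than $L$ if it is represented in $\{S<L\}$.

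\begin{prop}\label{p:homology}
There exist a field $\F$, integers $\mu\geq1$, $u\geq0$, $v\geq1$, and a constant $C$ with the following property. For all large $j$ and all integers $1\leq i\leq j/2$, the group $H_{u+iv}(\PP_{j\mu};\F)$ contains a non-zero class of size less than $Cj$.
\end{prop}

The groups $H_r(\Mt;\Z)$ are finitely generated modules over the Noetherian ring $\Z[T^{\pm1}]$. The proof of the proposition depends on whether or not they all have finite rank as abelian groups.

\subsection{Universal covers with infinite-dimensional homology}

\begin{proof}[Proof of Proposition~\ref{p:homology} when $\dim H_*(\Mt;\Q)=\infty$]
Let $r\geq2$ be the smallest degree in which $H_r(\Mt;\Q)$ is infinite-dimensional. We apply Serre's Hurewicz theorem \cite{Ser} modulo the class of abelian groups of finite rank. It shows that the spherical classes span a subspace of finite codimension in $H_r(\Mt;\Q)$. The torsion submodule of $H_r(\Mt;\Q)$ over the principal ideal domain $\Q[T^{\pm1}]$ is finite-dimensional. So there are a spherical class $h$ and a $\Q[T^{\pm1}]$-linear map $H_r(\Mt;\Q)\to\Q[T^{\pm1}]$ sending $h$ to a non-zero Laurent polynomial $f$.

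Let $D$ be the span of $f$, that is, the difference between its highest and lowest exponents. Fix $m>D$ and $1\leq k\leq m-D$. A non-zero multiple of $T^m-1$ has span at least $m$. Hence $h,Th,\dots,T^{k-1}h$ are linearly independent modulo the image of $T^m-1$. Set $M_m=\Mt/\langle T^m\rangle$. By the Wang sequence
\[
H_r(\Mt;\Q)\xrightarrow{\ T^m-1\ }H_r(\Mt;\Q)\longrightarrow H_r(M_m;\Q),
\]
these classes remain independent in $M_m$. Choose $\alpha_1,\dots,\alpha_k\in H^r(M_m;\Q)$ with $\langle\alpha_i,T^{l-1}h\rangle=\delta_{il}$. Every path in $\PP_m$ closes up in $M_m$, which gives an evaluation map $\PP_m\times S^1\to M_m$. Pulling back $\alpha_i$ and integrating over $S^1$, we obtain classes $\hat\alpha_i\in H^{r-1}(\PP_m;\Q)$.

Let $w(y)$, $y\in S^{r-1}$, be a family of loops of duration one based at a point $x_0\in\Mt$, adjoint to a smooth sphere representing $h$. Let $\zeta$ be a smooth path from $x_0$ to $Tx_0$. We define $\Phi:(S^{r-1})^k\to\PP_m$ by starting from the path $\zeta*T\zeta*\dots*T^{m-1}\zeta$ and inserting the loop $T^{l-1}w(y_l)$ at the point $T^{l-1}x_0$, for $l=1,\dots,k$. Then $S\circ\Phi<Cm$, with $C$ independent of $k$ and $m$.

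If only $y_l$ varies, the resulting map $S^{r-1}\times S^1\to M_m$ represents $\pm T^{l-1}h$. Therefore $\Phi^*\hat\alpha_i$ is the pull-back of a generator of $H^{r-1}(S^{r-1};\Q)$ by the $i$-th projection. It follows that $\hat\alpha_1\smile\dots\smile\hat\alpha_k$ does not vanish on the image under $\Phi$ of the fundamental class. This image is thus a non-zero class of degree $k(r-1)$ and size less than $Cm$. The proposition holds with $\F=\Q$, $\mu=1$, $u=0$ and $v=r-1$.
\end{proof}

\subsection{Universal covers with finite-dimensional homology}
We now assume that $\dim H_*(\Mt;\Q)<\infty$. Then $H_*(\Mt;\Z)$ is annihilated by a polynomial $f\in\Z[T]$ with $f(0)\neq0$. Fix a prime $p$ dividing neither the leading nor the constant coefficient of $f$. The ring $\Z_{(p)}[T^{\pm1}]/(f)$ is a finitely generated $\Z_{(p)}$-module, and hence so is $H_*(\Mt;\Z_{(p)})$. In particular $H_*(\Mt;\F_p)$ is finite. As $\Mt$ is simply connected, the Serre spectral sequence shows that
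\begin{equation}\label{e:finite}
H_s(\Omega\Mt;\F_p)\text{ is finite for every }s.
\end{equation}

We first find classes in $\PP_0$. We use the following theorem of Gromov \cite{Gromov} (see also \cite{BZ}): for a closed simply connected Riemannian manifold $W$ there is a constant $C$ such that every homology class of $\Lambda(W;\id)$ of degree $k\geq1$ is represented in $\{E<Ck^2\}$.

\begin{lem}\label{l:contractible}
There are integers $u\geq0$, $v\geq1$ and a constant $C$ such that, for every $i\geq1$, the group $H_{u+iv}(\PP_0;\F_p)$ contains a non-zero class of size less than $Ci$.
\end{lem}

\begin{proof}
\emph{Step 1: a finite model.} We construct a finite simply connected complex $X$ and a map $X\to\Mt$ that is an isomorphism in homology with coefficients in $\Z_{(p)}$. Start with a point $X_1$. Suppose that we have a finite simply connected complex $X_r$ of dimension at most $r$, mapping to $\Mt$, such that $H_s(\Mt,X_r;\Z_{(p)})=0$ for $s\leq r$. By the $p$-local Hurewicz theorem,
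\[
\pi_{r+1}(\Mt,X_r)\otimes\Z_{(p)}\cong H_{r+1}(\Mt,X_r;\Z_{(p)}).
\]
This module is finitely generated, and we obtain $X_{r+1}$ by attaching finitely many $(r+1)$-cells that generate it. For $r=n$ the module embeds in $H_n(X_n;\Z_{(p)})$, so it is free, and the higher relative groups vanish. At that stage we attach cells along a basis, and $X=X_{n+1}$ is as required. By the comparison theorem for Serre spectral sequences, the map $X\to\Mt$ induces isomorphisms in $\F_p$-homology on based loop spaces, and then on free loop spaces.

\emph{Step 2: non-vanishing.} We have $H_n(M;\Q)\neq0$ and $n\geq2$. The Wang sequence $H_n(\Mt;\Q)\to H_n(M;\Q)\to H_{n-1}(\Mt;\Q)$ then shows that $\Mt$, and hence $X$, has non-zero reduced rational homology. An argument of Sullivan (see \cite{VS}) now shows that the free loop space $\Lambda X$ has rational cohomology in an arithmetic progression of degrees. We recall it.

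The minimal model of $X$ has generators of odd degree, as otherwise $H^*(X;\Q)$ would be a non-trivial polynomial algebra. Let $y$ be one of lowest degree, and let $x_1,\dots,x_s$ be the generators of degree less than that of $y$. The $x_l$ are even and closed, and $\diff y$ is a polynomial in them. The model of $\Lambda X$ has an additional generator $\bar z$ of degree $|z|-1$ for each generator $z$. The $\bar x_l$ are odd and closed, and $\diff\bar y$ lies in the ideal they generate. Hence $\bar x_1\cdots\bar x_s\,\bar y^{\,i}$ is closed. It is not exact, because the differential takes values in the ideal generated by the unbarred generators.

Thus $H_{u+iv}(\Lambda X;\Q)\neq0$ for all $i\geq1$, where $u=\sum_l(|x_l|-1)$ and $v=|y|-1$. The integral homology of $\Lambda X$ is finitely generated in each degree, so
\[
H_{u+iv}(\PP_0;\F_p)\cong H_{u+iv}(\Lambda X;\F_p)\neq0.
\]

\emph{Step 3: size.} Let $W$ be the boundary of a smooth regular neighborhood of $X$ in a Euclidean space of large dimension. It is a closed simply connected manifold, and the natural map $W\to X$ has a right homotopy inverse. Let $\varphi:W\to\Mt$ be a smooth map homotopic to the composition $W\to X\to\Mt$. By Step 1, $\varphi$ induces a surjection on the $\F_p$-homology of the free loop spaces. Since $\varphi$ is Lipschitz, Gromov's theorem implies that every class in $H_k(\Lambda(\Mt;\id);\F_p)$, $k\geq1$, is represented in $\{E<Ck^2\}$. Giving the loops duration $k$, we obtain a class of size less than $(1+C)k$.
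\end{proof}

The next lemma moves these classes to the non-contractible components. If $\LL_\mu\to M$ had a continuous section, concatenation with it would do the job. A section need not exist, but we show that for a suitable $\mu$ there is one at the level of chains modulo $p$.

\begin{lem}\label{l:periodicity}
There exist an integer $\mu\geq1$, a constant $L_0$ and, for every $m\geq0$, a degree-preserving isomorphism $H_*(\PP_m;\F_p)\to H_*(\PP_{m+\mu};\F_p)$ that sends classes of size less than $L$ to classes of size less than $L+L_0$, for all $L$.
\end{lem}

\begin{proof}
All singular chains have coefficients in $\F_p$. Fix a triangulation of $M$ and an ordering of its vertices. For a simplex $\sigma$, let $U_\sigma$ be its open star and $K_\sigma$ its closed star. Both shrink when $\sigma$ grows, and $U_\sigma$ is the intersection of the open stars of the vertices of $\sigma$.

\emph{Step 1: an algebra of local sections.} For $m\geq1$, let $\Gamma_m(\sigma)$ be the space of continuous sections of $\LL_m\to M$ over $K_\sigma$. Since $K_\sigma$ is compact and contractible, evaluation at any point is a homotopy equivalence from $\Gamma_m(\sigma)$ to a fibre. In particular $\Gamma_m(\sigma)$ is path-connected. Pointwise concatenation $\Gamma_m(\sigma)\times\Gamma_{m'}(\sigma)\to\Gamma_{m+m'}(\sigma)$ is associative and commutes with restrictions. Through the Eilenberg--Zilber shuffle map it induces an associative product $*$ on chains.

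Consider the \v Cech complexes
\[
R_m=\bigoplus_{r,s\geq0}\ \prod_{\dim\sigma=r}C_s(\Gamma_m(\sigma)).
\]
The summand $(r,s)$ has degree $s-r$, and the differential is the signed sum of the singular boundary and the \v Cech coboundary. With the usual Koszul signs, the cup product
\[
(\xi\cdot\eta)[v_0,\dots,v_r]=\sum_{l=0}^r\pm\,\xi[v_0,\dots,v_l]*\eta[v_l,\dots,v_r]
\]
makes $\bigoplus_{m\geq1}R_m$ a differential graded algebra without unit. Filtering by $r$, we obtain a multiplicative spectral sequence with
\[
\mathsf E_1^{r,s}(R_m)=\prod_{\dim\sigma=r}H_s(\Gamma_m(\sigma);\F_p),
\qquad
d_q:\mathsf E_q^{r,s}\to\mathsf E_q^{r+q,\,s+q-1}.
\]
All the groups $\mathsf E_q^{r,s}(R_m)$ are finite by~\eqref{e:finite}, and $d_q=0$ for $q>n$.

\emph{Step 2: a permanent cycle.} Let $e\in\mathsf E_1^{0,0}(R_1)$ assign to each vertex the class of a point. We claim that some power of $e$ survives to the last page. Call an element $x\in\mathsf E_q^{0,0}(R_\nu)$ \emph{invertible} if left and right multiplication by $x$ are bijections $\mathsf E_q(R_m)\to\mathsf E_q(R_{m+\nu})$ for all $m\geq1$. Concatenation with a fixed section is a homotopy equivalence, so $e$ is invertible on the first page.

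Suppose that a power $x$ of $e$ survives to page $q$ and is invertible there. Let $\lambda$ and $\lambda'$ denote left and right multiplication by $x$. They commute, by associativity. Hence $A=\lambda^{-1}\lambda'$ is an automorphism of each group $\mathsf E_q^{r,s}(R_m)$, and it commutes with $\lambda$. By the Leibniz rule,
\[
d_q(x^j)=\sum_{l=0}^{j-1}\lambda^{j-1-l}(\lambda')^{l}(d_qx)=\lambda^{j-1}\big(1+A+\dots+A^{j-1}\big)\,d_qx.
\]
This vanishes when $j$ is $p$ times the order of $A$ on the finite $\F_p$-vector space containing $d_qx$. For such $j$, left and right multiplication by $x^j$ are bijections of page $q$ that commute with $d_q$. So $x^j$ survives to page $q+1$ and is invertible there. The claim follows after $n$ steps.

We have obtained an integer $\mu\geq1$ and a cycle $\varepsilon\in R_\mu$ of degree zero such that, for every vertex $v$, the $0$-chain $\varepsilon[v]$ is homologous to a point of $\Gamma_\mu(v)$. The cycle $\varepsilon$ involves finitely many singular simplices, each of which is a compact family of loops. Let $L_0$ be an upper bound for the sizes of all these loops.

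\emph{Step 3: multiplication by the cycle.} For $m\geq0$, consider the Mayer--Vietoris complex
\[
D_m=\bigoplus_{r,s\geq0}\ \bigoplus_{\dim\sigma=r}C_s(\PP_m|_{U_\sigma}),
\]
where $\PP_m|_{U}$ is the preimage of $U$ under the base point map $\PP_m\to M$, and the summand $(r,s)$ has degree $s+r$. Let $D_m^{<L}$ be the subcomplex defined in the same way from the open subset $\{S<L\}$. The natural augmentations $D_m\to C_*(\PP_m)$ and $D_m^{<L}\to C_*(\{S<L\})$ are quasi-isomorphisms.

A section in $\Gamma_\mu(\sigma)$ acts on $\PP_m|_{U_\sigma}$: we precede each loop by the value of the section at its base point, and keep the chosen lift of the base point. This gives continuous maps $\Gamma_\mu(\sigma)\times\PP_m|_{U_\sigma}\to\PP_{m+\mu}|_{U_\sigma}$, compatible with restrictions and inclusions. For a chain $z$ in the summand of $\sigma=[v_0,\dots,v_r]$, we define the cap product
\[
\varepsilon\frown z=\sum_{l=0}^r\pm\,\varepsilon[v_l,\dots,v_r]*z,
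\]
where the $l$-th term is placed in the summand of $[v_0,\dots,v_l]$. As $\varepsilon$ is a cycle of degree zero, the usual boundary formula for cap products shows that this is a degree-preserving chain map $D_m\to D_{m+\mu}$. By additivity of the size, it sends $D_m^{<L}$ into $D_{m+\mu}^{<L+L_0}$.

This chain map does not increase $r$. On the quotients of the finite filtration by $r$, it acts as $z\mapsto\pm\,\varepsilon[v_r]*z$. In homology, the latter map agrees up to sign with concatenation by a single section. That concatenation is a map of fibre bundles $\PP_m|_{U_\sigma}\to\PP_{m+\mu}|_{U_\sigma}$ which is a homotopy equivalence on each fibre, so it induces an isomorphism in homology. Therefore $\varepsilon\frown{}$ is a quasi-isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:homology} when $\dim H_*(\Mt;\Q)<\infty$]
Apply Lemma~\ref{l:periodicity} $j$ times to the classes of Lemma~\ref{l:contractible}. For $1\leq i\leq j$, the result is a non-zero class in $H_{u+iv}(\PP_{j\mu};\F_p)$ of size less than $Ci+jL_0\leq(C+L_0)j$.
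\end{proof}

\section{Multiplicity results}\label{s:mult}

\subsection{First Betti number at least two}
In this case minimizers suffice, as in \cite[Section~3.1]{Maz}. The fundamental group is otherwise arbitrary.

\begin{prop}\label{p:rank2}
If a finite cover of $M$ has first Betti number at least two, then $N_I(\ell)\geq c\,\ell^2$ for all large $\ell$.
\end{prop}

\begin{proof}
By~\eqref{e:cover} we may assume that $\pi_1(M)$ surjects onto $\Z^2$. Each $m\in\Z^2$ is the image of an element of word length at most $C|m|$. If $m\neq0$ and $\theta+m\neq0$, the corresponding component contains no constant curves. Minimizing $E$ on it gives a geodesic $\beta_m\in\GG(C|m|)$. By~\eqref{e:degree}, $d(\beta_m)$ is a positive multiple of $\theta+m$. It is therefore enough to show that the points $\theta+m$, for $m\in\{1,\dots,R\}^2$, lie on at least $cR^2$ distinct rays from the origin.

The points $\theta+m$, $m\in\Z^2$, lie on infinitely many rays, so some $\beta_m$ is ordinary. By~\eqref{e:degree} and Lemma~\ref{l:ordinary}, $\kappa\theta\in\Z^2$. Write $\theta=a/q$, with $a=(a_1,a_2)\in\Z^2$, $q\geq1$ and $\gcd(a_1,a_2,q)=1$. Suppose that a prime $p$ divides both coordinates of a non-zero vector $a+qm$, with $m\in\{1,\dots,R\}^2$. Then $p\leq CR$ and $p$ does not divide $q$, so $m$ is determined modulo $p$. The number of such $m$ for which $a+qm$ is not primitive is thus at most
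\[
1+\sum_{p\leq CR}\Big(\frac Rp+1\Big)^2\leq R^2\sum_p\frac1{p^2}+O(R\log R).
\]
Since $\sum_p p^{-2}<1$, and distinct primitive vectors span distinct rays, the claim follows.
\end{proof}

\subsection{Infinite cyclic fundamental groups}
Let $M$ be orientable with $\pi_1(M)=\Z$. We denote by $\Lambda_m$ the component of $\Lambda(M;I)$ corresponding to $m\in\Z$, and we take $\mu$ from Proposition~\ref{p:homology}.

\begin{lem}\label{l:component}
There are constants $c_0,C_0>0$ such that, for all large $j$, at least $c_0j$ distinct geodesics $\beta\in\GG$ have a critical orbit $(\beta,L)$ in $\Lambda_{j\mu}$ with $L\leq C_0j$.
\end{lem}

\begin{proof}
Linear reparametrization followed by $\iota$ is a homotopy equivalence $\LL_{j\mu}\to\Lambda_{j\mu}$ that preserves starting points. It lifts to a homotopy equivalence from $\PP_{j\mu}$ to the covering space $\Mt\times_M\Lambda_{j\mu}$. By~\eqref{e:iota} and~\eqref{e:size}, the classes of Proposition~\ref{p:homology} become classes of this covering space represented over $\{E<Cj^2\}$. They occupy $\lfloor j/2\rfloor$ distinct degrees.

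We apply Lemma~\ref{l:morse} in each of these degrees. The Morse index is constant along a critical orbit, so one critical orbit can serve for at most $2n+1$ degrees. For large $j$ we have $\theta+j\mu>0$, and $\Lambda_{j\mu}$ contains no constant curves. We thus obtain at least $\lfloor j/2\rfloor/(2n+1)$ critical orbits $(\beta,L)$ with $L\leq C_0j$. In the component $\Lambda_{j\mu}$, equation~\eqref{e:degree} determines $L$ in terms of $\beta$. Hence these critical orbits belong to distinct geodesics.
\end{proof}

\begin{prop}\label{p:cyclic}
If $M$ is orientable and $\pi_1(M)=\Z$, then~\eqref{e:main} holds.
\end{prop}

\begin{proof}
Given a large $\ell$, set $J=\lfloor\ell/(2C_0)\rfloor$. We consider the components $\Lambda_{j\mu}$ with $J\leq j\leq2J$. The critical orbits provided by Lemma~\ref{l:component} in these components have shift at most $\ell$.

\emph{The upper limit.} There are at least $c\,\ell^2$ such critical orbits in total. By~\eqref{e:iterates}, a geodesic $\beta\in\GG(\ell)$ accounts for at most $1+\ell/P(\beta)\leq2\ell/\tau(\beta)$ of them. Hence, for all large $\ell$,
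\[
c\,\ell\leq\sum_{\beta\in\GG(\ell)}\frac1{\tau(\beta)}=\frac{\#\GG(\ell)}{\ell}+\int_0^\ell\frac{\#\GG(s)}{s^2}\,\diff s.
\]
The set $\GG(s)$ is empty for small $s$. If $\#\GG(s)$ were $o(s^2)$ as $s\to\infty$, the right-hand side would be $o(\ell)$. This proves the second inequality in~\eqref{e:main}.

\emph{The lower limit.} Let $(\beta,L)$ be one of our critical orbits in $\Lambda_{j\mu}$, with $\beta$ ordinary. Such orbits exist for large $j$, since there are finitely many exceptional geodesics. By~\eqref{e:degree} and Lemma~\ref{l:ordinary},
\[
\kappa\theta+\kappa\mu j=\frac{\kappa L}{P(\beta)}\cdot d(\beta)
\]
is a product of two positive integers. In particular $\kappa\theta\in\Z$. Set
\[
\delta=\gcd(\kappa\theta,\kappa\mu)\geq1,\qquad q_j=\frac{\kappa\theta}{\delta}+\frac{\kappa\mu}{\delta}\,j,
\]
so that $d(\beta)$ divides $\delta q_j$. By the prime number theorem for arithmetic progressions, $q_j$ is prime for at least $cJ/\log J$ values of $j\in[J,2J]$. For large $J$, all these primes exceed $\delta$.

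Fix such a $j$. Either $d(\beta)$ divides $\delta$, or $q_j$ divides $d(\beta)$. In the first case,
\[
\tau(\beta)\leq P(\beta)=\frac{L\,d(\beta)}{\theta+j\mu}\leq\frac{C_0\,j\,\delta}{\theta+j\mu}\leq2C_0\delta,
\]
so $\beta$ belongs to the finite set $\GG(2C_0\delta)$. After discarding this set and the exceptional geodesics, we are left with at least $c_0j-C$ geodesics $\beta\in\GG(\ell)$ such that
\[
q_j\mid d(\beta)\mid\delta q_j.
\]
No geodesic satisfies this condition for two distinct primes $q_j,q_{j'}>\delta$, because $q_j$ would then divide $\delta q_{j'}$. Summing over $j$, we conclude that
\[
\#\GG(\ell)\geq\frac{cJ}{\log J}\,(c_0J-C)\geq c\,\frac{\ell^2}{\log\ell}.
\qedhere
\]
\end{proof}

\subsection{Solvable and linear fundamental groups}
A finitely generated group has exponential conjugacy growth if the number of conjugacy classes that meet the ball of radius $R$ in a word metric is at least $e^{cR}$ for large $R$. This holds for finitely generated solvable groups that are not virtually nilpotent, by Breuillard and de Cornulier \cite{BC}. It also holds for finitely generated linear groups that are not virtually solvable, by Breuillard, de Cornulier, Lubotzky and Meiri \cite{BCLM}.

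\begin{proof}[Proof of Theorem~\ref{t:main}]
We pass to finite covers by means of~\eqref{e:cover}. If $\pi_1(M)$ is virtually cyclic, then $M$ has an orientable finite cover with fundamental group $\Z$, and Proposition~\ref{p:cyclic} applies.

If $\pi_1(M)$ is virtually nilpotent but not virtually cyclic, it has a non-cyclic torsion-free nilpotent subgroup of finite index. The abelianization of such a group has rank at least two, and Proposition~\ref{p:rank2} applies.

In the remaining cases, the results just quoted show that the fundamental group of a finite cover has exponential conjugacy growth. We work on that cover. By Section~\ref{s:topology}, for large $\ell$ at least $e^{c\ell}$ components of $\Lambda(M;I)$ have a non-constant minimizer of energy at most $\ell^2$. By~\eqref{e:iterates}, each geodesic accounts for at most $C\ell$ of them. Hence $N_I(\ell)$ grows exponentially.
\end{proof}

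\subsection{Residually finite fundamental groups}
We use the following result \cite[Theorem~1.1]{BCEL}: an infinite residually finite group that is the union of the conjugates of finitely many cyclic subgroups is infinite cyclic or infinite dihedral. Invariant geodesics naturally produce cosets of cyclic subgroups. The point of the proof below is that, modulo the center, these cosets lie in finite sets or in virtually cyclic subgroups.

\begin{proof}[Proof of Theorem~\ref{t:rf}]
Assume by contradiction that $\GG=\{\beta_1,\dots,\beta_s\}$ is finite, and write $\tau_i=\tau(\beta_i)$ and $P_i=P(\beta_i)$. We let $\pi=\pi_1(M)$ act on the universal cover $\Mt$ by deck transformations. The homotopy $I_t$ lifts to a homotopy from the identity to an isometry $\tilde I$ of $\Mt$, which commutes with $\pi$. Likewise, the flow of a Killing field on $M$ lifts to a flow that commutes with $\pi$. The component of $\Lambda(M;I)$ associated with $h\in\pi$ consists of the curves having a lift with $\tilde\gamma(t+1)=h\tilde I\tilde\gamma(t)$.

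Choose lifts $\tilde\beta_i$, and define $b_i,h_i\in\pi$ by
\[
b_i\tilde\beta_i(t)=\tilde\beta_i(t+P_i),\qquad h_i\tilde I\tilde\beta_i(t)=\tilde\beta_i(t+\tau_i).
\]
Since $\pi$ acts freely, $b_i$ and $h_i$ commute, and every deck transformation that acts on $\tilde\beta_i$ by time translation is a power of $b_i$.

Now minimize $E$ on the component of an arbitrary $h\in\pi$. Apart from finitely many conjugacy classes, the minimizer is not constant, and so lies in a critical orbit $(\beta_i,\tau_i+jP_i)$. Then $h$ is conjugate to $b_i^jh_i$. Thus $\pi$ is covered by the conjugates of a finite set and of the cosets $\langle b_i\rangle h_i$. We examine these cosets modulo the center $Z$ of $\pi$.

Suppose that $\beta_i$ is ordinary. Write $I^\kappa=\exp(Y)$ with $Y$ in the Lie algebra of $G_0$, and let $\psi_t$ be the lifted flow of $Y$. Then $z=\tilde I^\kappa\psi_{-1}$ is a deck transformation commuting with $\pi$, so $z\in Z$. The flow $\psi_t$ fixes $\tilde\beta_i$ pointwise. Hence $h_i^\kappa z=(h_i\tilde I)^\kappa\psi_{-1}$ translates $\tilde\beta_i$, and is a power of $b_i$. The image of the abelian group $\langle b_i,h_i\rangle$ in $\pi/Z$ therefore has rank at most one.

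Suppose that $\beta_i$ is exceptional. Then $\chi_{\beta_i}$ is non-trivial on some circle subgroup of $G_0$. Parametrize this circle as a flow of period one, and lift the flow to $\Mt$. Its time-one map is a central deck transformation, and it translates $\tilde\beta_i$ by a non-zero multiple of $P_i$. So a non-zero power of $b_i$ is central, and the coset $\langle b_i\rangle h_i$ has finite image in $\pi/Z$.

Let $\bar\pi$ be any residually finite quotient of $\pi$, and let $Q$ be the quotient of $\bar\pi$ by its center. The group $Q$ is residually finite, since a non-central element of $\bar\pi$ remains non-central in some finite quotient. It is also a quotient of $\pi/Z$. Hence it is covered by the conjugates of a finite set $F$ and of finitely many finitely generated abelian groups $A_i$ of rank at most one.

Choose a normal subgroup $Q'$ of finite index in $Q$ that contains no non-trivial element of $F$ and no non-trivial torsion element of any $A_i$. The groups $A_i\cap Q'$ are cyclic, and their $Q$-conjugates cover $Q'\setminus\{1\}$. These conjugates fall into finitely many $Q'$-conjugacy classes of subgroups. By \cite[Theorem~1.1]{BCEL}, $Q'$ is finite, infinite cyclic or infinite dihedral. So $Q$ has a cyclic subgroup of finite index. The preimage of this subgroup in $\bar\pi$ is a central extension of a cyclic group, and is therefore abelian.

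We have shown that every residually finite quotient $\bar\pi$ of $\pi$ is virtually abelian. If $\pi$ is itself infinite and residually finite, Theorem~\ref{t:main} contradicts the finiteness of $\GG$. If some $\bar\pi$ is not virtually cyclic, then a finite cover of $M$ has first Betti number at least two, and Proposition~\ref{p:rank2} gives the contradiction.
\end{proof}

\end{document}
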